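\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\nb}{\nabla}
\newcommand{\I}{\infty}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\td}{\tilde}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Asymptotic stability of large Landau solutions]{Asymptotic stability of large Landau solutions in $L^3$ and related Lorentz spaces}
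\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known stability theorems for Landau solutions of the 3D Navier-Stokes equations require the Landau solution to be small. We prove that Landau solutions of any size, outside a discrete set of parameters, are asymptotically stable under small perturbations in $L^{3,q}$ for $1\le q<\infty$. No symmetry is imposed. In weak-$L^3$, a small perturbation decays if and only if its heat flow does. The main ingredient is a sum of squares identity on the sphere which holds for every Landau solution. It also shows that no other stationary solutions bifurcate from the Landau family.
\end{abstract}

\maketitle

\section{Introduction}

A perturbation $u$ of a Navier-Stokes flow $U$ in $\R^3$ evolves according to
\begin{equation}\label{eq.PNS}
\begin{cases}
\partial_t u-\Delta u+u\cdot\nb u+u\cdot\nb U+U\cdot\nb u+\nb \pi=0\\
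\nb\cdot u=0\\
u(x,0)=u_0.
\end{cases}
\end{equation}
The basic singular examples of $U$ are the Landau solutions. In spherical coordinates, with $\theta$ the angle to the $x_3$-axis, they are
\begin{equation}\label{eq.Landau}
U^c=\frac2r\Big(\frac{c^2-1}{(c-\cos\theta)^2}-1\Big)e_r-\frac{2\sin\theta}{r(c-\cos\theta)}\,e_\theta,\qquad 1<c<\I,
\end{equation}
and we put $U^\I=0$. The field $U^c$ solves the stationary Navier-Stokes equations with the force $\beta(c)e_3\delta_0$, where (see \cite[Lemma 8.2]{Tsai})
\begin{equation}\label{eq.force}
\frac{\beta(c)}{16\pi}=c+\frac{c^2}2\log\frac{c-1}{c+1}+\frac{4c}{3(c^2-1)}=\sum_{j\ge0}\Big(\frac43-\frac1{2j+3}\Big)c^{-2j-1}.
\end{equation}
As $c\downarrow1$ the flow becomes a thin, fast jet, and both $\beta(c)$ and $\|U^c\|_{L^{3,\I}}$ tend to infinity.

Karch and Pilarczyk \cite{KP} proved that $U^c$ is asymptotically stable in $L^2$ when $c$ is large, and with Schonbek \cite{KPS} they treated general small backgrounds. Li, Zhang and Zhang \cite{LZZ} obtained stability in $L^3$ for large $c$. Bradshaw and Wang \cite{BW} extended this to every $U$ which is small in $L^\I(0,\I;L^{3,\I})$, and to small data in $L^{3,q}$, $3\le q<\I$, or in the closure of the test functions in $L^{3,\I}$. Other singular backgrounds and other domains are studied in \cite{ZhZh,BP}. Each of these works treats the terms containing $U$ as a small perturbation of the Laplacian. This leaves the following question, on which we know of no earlier theorem.
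\begin{quote}
Does a Landau solution remain asymptotically stable when it is not small?
\end{quote}
Even local well-posedness is in doubt. Since $U^c$ is scale invariant, it does not become small on short time intervals.

We show that the answer is yes for all $c$ outside a discrete set. We begin with well-posedness. Mild solutions are understood as in \cite{BW}; see Definition \ref{def.mild}.

\begin{theorem}[Global well-posedness]\label{thrm.well}
There is a set $\cE\subset(1,\I)$, with $\cE\cap[c_0,\I)$ finite for every $c_0>1$, such that for each $c\in(1,\I]\setminus\cE$ there exist $\e,\e'>0$ with the following property. Let $1\le q\le\I$, and let $U$ and $u_0\in L^{3,q}$ be divergence free with
\[
\|U-U^c\|_{L^\I(0,\I;L^{3,\I})}\le\e,\qquad \|u_0\|_{L^{3,\I}}\le\e.
\]
Then \eqref{eq.PNS} has exactly one mild solution with $\sup_t\|u(t)\|_{L^{3,\I}}\le\e'$, and
\[
\sup_{t>0}\|u(t)\|_{L^{3,q}}\le C(c,q)\|u_0\|_{L^{3,q}}.
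\]
If $q<\I$, then $u\in C([0,\I);L^{3,q})$. If $q=\I$, then $u$ is weak-$*$ continuous on $[0,\I)$, and it is strongly continuous on $(0,\I)$ whenever $U$ is.
\end{theorem}

Our main result describes the behavior of this solution for large times.

\begin{theorem}[Asymptotic stability]\label{thrm.stab}
Let $c$, $U$, $u_0$ and $u$ be as in Theorem \ref{thrm.well}. The following hold with $C=C(c)$.
\begin{enumerate}
\item[(i)] If $q<\I$, then $\|u(t)\|_{L^{3,q}}\to0$ as $t\to\I$.
\item[(ii)] For every $q$, including $q=\I$,
\[
C^{-1}\limsup_{t\to\I}\|e^{t\Delta}u_0\|_{L^{3,\I}}\le\limsup_{t\to\I}\|u(t)\|_{L^{3,\I}}\le C\limsup_{t\to\I}\|e^{t\Delta}u_0\|_{L^{3,\I}}.
\]
\item[(iii)] If also $u_0\in L^p$ with $3/2\le p\le3$, then $\|u(t)\|_{L^3}\le Ct^{-\frac32(\frac1p-\frac13)}\|u_0\|_{L^p}$.
\end{enumerate}
\end{theorem}

The well-posedness and stability theorems of \cite{BW} correspond to the single value $c=\I$. Taking $U=U^c$ gives the stability of Landau solutions driven by arbitrarily large forces. Part (ii) gives decay for data in the closure of the test functions and rules it out for nonzero discretely self-similar data, so it also contains the counterexample of \cite{BW}. For small backgrounds, criteria in terms of the heat flow and algebraic decay rates have precedents in \cite{CK} and \cite{HS}, respectively.

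We have not been able to decide whether $\cE$ is empty. The set that we construct is, however, exactly the set of parameters for which the above statements fail.

\begin{theorem}[The exceptional set]\label{thrm.exc}
If $c\in\cE$, then for every $\la\in\C\setminus(-\I,0]$ there is a nonzero divergence free $\phi\in L^3$ with
\[
\la\phi-\Delta\phi+\mathbb P\nb\cdot(U^c\otimes\phi+\phi\otimes U^c)=0.
\]
Moreover, there are then nonzero time-periodic mild solutions $u$ of \eqref{eq.PNS} for which $u$ and $U-U^c$ are arbitrarily small in $L^\I(0,\I;L^3)$.
\end{theorem}

Fast round jets are known in fluid mechanics to amplify waves; see \cite{BG,SH03}. Theorem \ref{thrm.well} leaves room for a very large amplification, because we have no control of $\e$ or $C$ as $c\downarrow1$. It says that, for fixed $c\notin\cE$, the total amplification of a small perturbation is finite.

As in \cite{KP,LZZ}, we include $U^c$ in the linear operator. Following Kondratiev's approach to conical singularities \cite{Kon}, we reduce the Fredholm property of this operator on $L^3$ to a statement about homogeneous stationary solutions. This statement is the heart of the paper, and it has no exceptional parameters. Let $U_{\mathbf b}$ be the rotated Landau solution with force $\mathbf b\delta_0$. It depends smoothly on $\mathbf b\in\R^3\setminus\{0\}$, because $\beta'<0$ by \eqref{eq.force}.

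\begin{theorem}[Nondegeneracy]\label{thrm.nondeg}
Let $1<c<\I$ and $\si\in\R$. Let $(u,\pi)$ be a smooth complex valued solution of
\begin{equation}\label{eq.lin}
-\Delta u+U^c\cdot\nb u+u\cdot\nb U^c+\nb\pi=0,\qquad\nb\cdot u=0\qquad\text{in }\R^3\setminus\{0\},
\end{equation}
with $u$ and $\pi$ homogeneous of degrees $-1+i\si$ and $-2+i\si$. If $\si\neq0$, then $u=0$. If $\si=0$, then $u$ is a linear combination of the three fields $\partial_{\mathbf b_j}U_{\mathbf b}$ at $\mathbf b=\beta(c)e_3$.
\end{theorem}

The case $\si=0$ is due to Shi and Zhang \cite{SZ}, who built on \v Sver\'ak's conformal description of Landau solutions \cite{Sv}. For $\si\ne0$, Kwon and Tsai \cite{KT} studied axisymmetric $u$. They handled the swirl component analytically and gave numerical evidence for the remaining components when $c\ge1.01$. Steady disturbances of conical flows were computed earlier in \cite{SH98}. We test \eqref{eq.lin} against a field built from $u$ and the weight $(c-\cos\theta)^2$. This weight is essentially the reciprocal of the jet profile, and it is suggested by the classical substitution for parallel shear flows used by Howard \cite{How}. The resulting quadratic form can be written in terms of squares for every $c$.

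\v Sver\'ak \cite{Sv} conjectured that every stationary solution in $\R^3\setminus\{0\}$ with $|u|\le C/|x|$ is a Landau solution. This is known for small $C$ \cite{KS,MT} and under various self-similarity assumptions \cite{Sv,SZ}. Theorem \ref{thrm.nondeg} yields the conjecture near the whole Landau family, which answers the bifurcation question of \cite{KT}.

\begin{corollary}[No bifurcation]\label{cor.rigid}
For every $c\in(1,\I)$ there is $\e>0$ such that every smooth solution of the stationary Navier-Stokes equations in $\R^3\setminus\{0\}$ with $|u(x)-U^c(x)|\le\e/|x|$ is a Landau solution.
\end{corollary}

\bigskip
\noindent\textbf{Organization:} Section \ref{sec.prelim} fixes notation and states the results we quote. Theorem \ref{thrm.nondeg} is proved in Section \ref{sec.sos}. In Section \ref{sec.res} we define $\cE$, bound the resolvent and prove Corollary \ref{cor.rigid}. Section \ref{sec.fp} is devoted to Theorem \ref{thrm.well}, and Section \ref{sec.decay} to Theorems \ref{thrm.stab} and \ref{thrm.exc}.

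\section{Definitions and preliminaries}\label{sec.prelim}

We write $\|\cdot\|_{p,q}$ for a norm on the Lorentz space $L^{p,q}(\R^3)$, where $1<p<\I$ and $1\le q\le\I$. For $3/2<m<\I$ define $m_*$ by $1/m_*=1/m+1/3$. O'Neil's inequalities \cite{ON} give
\begin{equation}\label{eq.oneil}
\|fg\|_{m_*,q}\lesssim\|f\|_{3,\I}\|g\|_{m,q},\qquad\||x|^{-2}*f\|_{m,q}\lesssim\|f\|_{m_*,q},
\end{equation}
as well as $L^{s,1}*L^{p,\I}\subset L^\ell$ when $1<s,p,\ell<\I$ and $1+1/\ell=1/s+1/p$. If $1<p_0<3<p_1<\I$ and $1/3=(1-\vartheta)/p_0+\vartheta/p_1$, then by \cite{BL}
\begin{equation}\label{eq.interp}
(L^{p_0,\I},L^{p_1,\I})_{\vartheta,q}=(L^{p_0},L^{p_1})_{\vartheta,q}=L^{3,q},\qquad\|f\|_{3,1}\lesssim\|f\|_{p_0,\I}^{1-\vartheta}\|f\|_{p_1,\I}^{\vartheta}.
\end{equation}
Functions of $(x,t)$ are always jointly measurable. We denote the Leray projector by $\mathbb P$, and we set
\[
v\odot w=v\otimes w+w\otimes v,\qquad\cT_0F(t)=\int_0^te^{(t-s)\Delta}\mathbb P\nb\cdot F(s)\,ds.
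\]
For $F\in L^\I(0,\I;L^{3/2,\I})$ this integral converges in $L^\ell$ whenever $3/2<\ell<3$.

\begin{definition}\label{def.mild}
A mild solution of \eqref{eq.PNS} is a field $u\in L^\I(0,\I;L^{3,\I})$ such that
\[
u(t)=e^{t\Delta}u_0-\cT_0(u\otimes u+U\odot u)(t)\qquad\text{for all }t>0.
\]
\end{definition}

\subsection{The Stokes resolvent}
Let $\Lambda=\C\setminus(-\I,0]$. For $\la\in\Lambda\cup\{0\}$ put
\[
R_\la=(\la-\Delta)^{-1}\mathbb P\nb\cdot{},\qquad K_\la v=R_\la(U^c\odot v).
\]
Let $g_\la=e^{-\sqrt\la|x|}/(4\pi|x|)$. The convolution kernel $\Gamma_\la$ of $R_\la$ is a combination of first derivatives of $g_\la$ and third derivatives of $(g_0-g_\la)/\la$. When $\la=0$ the latter function is replaced by $-|x|/(8\pi)$, so $\Gamma_0$ is homogeneous of degree $-2$. Expanding the exponential near $x=0$ gives
\begin{equation}\label{eq.kernel}
|\Gamma_\la(x)|\lesssim\min(|x|^{-2},|x|^{-4}),\qquad|\Gamma_\la(x)-\Gamma_0(x)|\lesssim\min(1,|x|^{-2}),
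\end{equation}
locally uniformly in $\la\in\Lambda$. By \eqref{eq.oneil}, $K_\la$ is bounded on $L^m(\R^3;\C^3)$ for $3/2<m<\I$. The formula $R_\la=(I+(1-\la)(\la-\Delta)^{-1})R_1$ shows that $K_\la$ is holomorphic in $\la\in\Lambda$. By \eqref{eq.Landau} it is also holomorphic in the parameter $1/c$ on the unit disc. Since $U^c$ is homogeneous,
\begin{equation}\label{eq.scaling}
K_{\rho^2\la}\big(v(\rho\,\cdot)\big)=(K_\la v)(\rho\,\cdot)\qquad\text{for all }\rho>0.
\end{equation}

\subsection{Three results from operator theory}

\begin{theorem}[Bochner and Phillips \cite{BoPh}]\label{thrm.wiener}
Let $\mathcal B$ be a unital Banach algebra and $\cK\in L^1(\R;\mathcal B)$. If $1+\widehat\cK(\si)$ is invertible for every $\si\in\R$, then $(1+\widehat\cK)^{-1}=1+\widehat{\cK'}$ for some $\cK'\in L^1(\R;\mathcal B)$.
\end{theorem}

\begin{theorem}[Analytic Fredholm theorem {\cite[Section XI.8]{GGK}}]\label{thrm.fredholm}
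Consider a holomorphic family of Fredholm operators on a connected open set $\Omega\subset\C$. If one member is invertible, then the parameters of the non-invertible members have no accumulation point in $\Omega$.
\end{theorem}

\begin{theorem}[Shneiberg; see {\cite[Theorem A.1]{ABES}}]\label{thrm.shn}
Let $L$ be bounded on $L^2$ and $L^4$ and invertible on $L^3$. Then there are exponents $2<m_0<3<m_1<4$ such that $L$ is invertible on $L^{m_0}$ and $L^{m_1}$, and the inverses agree on $L^{m_0}\cap L^{m_1}$. The exponents and the bounds for these inverses depend only on bounds for $L$ on $L^2$ and $L^4$ and for $L^{-1}$ on $L^3$.
\end{theorem}

\section{A sum of squares argument}\label{sec.sos}

In this section $1<c<\I$ and all integrals are over the unit sphere $S^2$. Differential operators applied to objects on $S^2$ are those of the round metric. For a tangent field $v$ let $Jv=e_r\times v$ and $\curl v=-\dv Jv$. Put
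\[
\mu=\cos\theta,\qquad d=c-\mu,\qquad k=c^2-1,\qquad n=\nb d,\qquad\eta=\frac nd,\qquad E=\frac k{d^2}.
\]
Then $U^c=r^{-1}(-2\eta+(2E-2)e_r)$. The Hessian of $d$ is $\mu$ times the metric, and $|n|^2=1-\mu^2$. Hence
\begin{equation}\label{eq.d}
|n|^2-2\mu d=d^2-k,\qquad\dv\eta=E-1.
\end{equation}
To a tangent field $v$ we attach the scalars
\begin{gather*}
A=-\dv v,\qquad B=\curl v,\qquad a=\eta\cdot v,\qquad b=J\eta\cdot v,\\
\td A=A-2a=-d^{-2}\dv(d^2v),\qquad\td B=B-2b=d^2\curl(d^{-2}v).
\end{gather*}
Finally let $\cM\phi=-d^{-2}\dv(d^2\nb\phi)$. By \eqref{eq.d},
\begin{equation}\label{eq.M}
-\dv\big(d^{-2}\nb(d^2\phi)\big)=\cM\phi+(2-2E)\phi.
\end{equation}

\subsection{The equations on the sphere}
Let $(u,\pi)$ be as in Theorem \ref{thrm.nondeg}. Set $z=i\si$ and $N=(1+z)(2-z)$, and write
\[
u=r^{z-1}(v+fe_r),\qquad\pi+U^c\cdot u=r^{z-2}h,
\]
where $v$ is a complexified tangent field and $f,h$ are functions on $S^2$. The condition $\nb\cdot u=0$ reads $A=(1+z)f$. With $g=zv-\nb f$ we have
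\[
\nb\times u=r^{z-2}(Jg+Be_r),\qquad\nb\times U^c=-2r^{-2}J\nb E.
\]
The first equation in \eqref{eq.lin} says that the following four fields sum to zero:
\begin{align*}
r^{3-z}\,\nb\times(\nb\times u)&=(1-z)g-J\nb B+(\dv g)e_r,\\
r^{3-z}\,(\nb\times u)\times U^c&=(2E-2)g-2BJ\eta+2(\eta\cdot g)e_r,\\
r^{3-z}\,(\nb\times U^c)\times u&=-2f\nb E-4Ea\,e_r,\\
r^{3-z}\,\nb(\pi+U^c\cdot u)&=\nb h+(z-2)he_r.
\end{align*}
Let $H=h-(2E-1-z)f$. The tangential part of the sum gives
\begin{equation}\label{eq.tan}
z(2E-1-z)v+\nb H=d^{-2}J\nb(d^2B).
\end{equation}
In the radial part we use $\dv g+2\eta\cdot g=\cM f-z\td A$ and $-4Ea=2E\td A-2E(1+z)f$. After multiplication by $1+z$ it becomes
\begin{equation}\label{eq.rad}
NH=\cM A+(N-6E)A+(1+z)(2E-z)\td A.
\end{equation}
By \eqref{eq.M}, the curl of \eqref{eq.tan} is
\begin{equation}\label{eq.vort}
\cM B+(2-2E-z-z^2)B+2zE\td B=0.
\end{equation}
Multiplying \eqref{eq.tan} by $Nd^2\bar v$ and integrating by parts gives
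\[
\int d^2\Big\{NH\overline{\td A}+N|B|^2+Nz(2E-1-z)|v|^2\Big\}=0.
\]
We substitute \eqref{eq.rad} and add the integral of \eqref{eq.vort} against $d^2\overline{\td B}$. The result is
\begin{equation}\label{eq.G}
\begin{split}
\int d^2\Big\{&\big[\cM A+(N-6E)A+(1+z)(2E-z)\td A\big]\overline{\td A}\\
&+\big[\cM B+(2-2E-z-z^2)B+2zE\td B\big]\overline{\td B}+N|B|^2+Nz(2E-1-z)|v|^2\Big\}=0.
\end{split}
\end{equation}
Here $N=2+\si^2+i\si$ and $-z-z^2=\si^2-i\si$, while
\[
\re\big[(1+z)(2E-z)\big]=2E+\si^2,\qquad\re\big[Nz(2E-1-z)\big]=\si^4+(3-2E)\si^2.
\]
Write $v=v'+iv''$ with $v'$ and $v''$ real. The real part of \eqref{eq.G} is then
\begin{equation}\label{eq.real}
\sum_{w\in\{v',v''\}}\Big(G_0(w)+\si^2G_1(w)+\si^4\int d^2|w|^2\Big)=2\si\im\int d^2(B\bar b-A\bar a),
\end{equation}
where the quadratic forms $G_0$ and $G_1$ are defined on real fields by
\begin{align*}
G_0(v)&=\int d^2\Big\{\big[\cM A+(2-6E)A+2E\td A\big]\td A+\big[\cM B+(2-2E)B\big]\td B+2B^2\Big\},\\
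G_1(v)&=\int d^2\Big\{A\td A+\td A^2+B\td B+B^2+(3-2E)|v|^2\Big\}.
\end{align*}

\subsection{Integral identities}
In this subsection all tangent fields are \emph{real}, and complex numbers serve only to record components. In a local orthonormal frame $(\tau_1,\tau_2)$ with $\tau_2=J\tau_1$, we identify $v$ with $v_1+iv_2$ and use the covariant operators
\[
D=\nb_1-i\nb_2,\qquad\bar D=\nb_1+i\nb_2.
\]
These are the usual spin lowering and raising operators. They obey the Leibniz rule, they are exchanged by conjugation, and one may integrate by parts with each of them. On scalars $D\bar D=\Delta$. On vector fields $D\bar Dv=\bar DDv+2v$, because the curvature equals one. In this notation
\begin{gather*}
Z:=Dv=-A+iB,\qquad\bar\eta v=a+ib,\qquad\cM=-D\bar D-\bar\eta\bar D-\eta D,\\
Dd=-D\mu=\bar n,\qquad Dn=2\mu,\qquad D\bar n=0,\qquad D\eta=E-1,\qquad D\bar\eta=-\bar\eta^2.
\end{gather*}
We also introduce
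\[
\Sigma=d^{-2}\bar D(d^2v)=\bar Dv+2\eta v,
\]
which vanishes exactly when $d^2v$ is a conformal Killing field. When two fields are present, a subscript shows which one is meant.

\begin{lemma}\label{lem.id}
For smooth real tangent fields $v$ and $w$, and for $j\in\{0,2\}$,
\begin{align}
\int d^j(Aa+Bb)&=\frac{j-1}2\int d^j(a^2-b^2),\label{id1}\\
\int d^2|\Sigma|^2&=\int d^2\big\{A^2+B^2-2E|v|^2\big\},\label{id2}\\
\int|\Sigma|^2&=\int\big\{A^2+B^2+(2-4E)|v|^2+8Aa+6a^2+2b^2\big\},\label{id3}\\
\int d^2(B_vb_w-A_va_w)&=\int d^2\big\{(1-E)\,v\cdot w-\re(\eta v\bar\Sigma_w)\big\},\label{id4}\\
-2\int d^2(a\cM A+b\cM B)&=\int d^2\big\{(1-E)(A^2-B^2)+2(a^2-b^2)\big\}.\label{id5}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{id1}, take real parts in
\[
\int d^j\bar\eta vZ=\frac12\int d^j\bar\eta\,D(v^2)=-\frac{j-1}2\int d^j\bar\eta^2v^2.
\]
For \eqref{id2}, the commutation relation gives $D\Sigma=d^{-2}\bar D(d^2Z)+2Ev$. Multiply this by $d^2\bar v$ and integrate by parts on both sides.

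For \eqref{id3}, expand $|\Sigma|^2=|\bar Dv|^2+4\re(\eta vD\bar v)+4(a^2+b^2)$. The commutation relation gives $\int|\bar Dv|^2=\int(|Z|^2-2|v|^2)$. Since $\re(Z\eta\bar v)=Bb-Aa$, integration by parts and \eqref{id1} give
\[
\re\int\eta vD\bar v=\int\big\{(1-E)|v|^2+Aa-Bb\big\}=\int\big\{(1-E)|v|^2+2Aa+\tfrac12(a^2-b^2)\big\}.
\]

The left side of \eqref{id4} equals $\re\int Z_v\,\eta\,d^2\bar w=-\re\int v\,D(\eta\,d^2\bar w)$. The identity follows because $D(\eta\,d^2\bar w)=(E-1)d^2\bar w+d^2\eta\bar\Sigma_w$.

For \eqref{id5}, we integrate the second order term by parts using $D(d\bar nv)=\bar n^2v+d\bar nZ$:
\[
\int d^2\bar\eta v\,\cM Z=-\int\big\{d\bar nv\,D\bar DZ+\bar n^2v\,\bar DZ+|n|^2v\,DZ\big\}=\int d\bar nZ\,\bar DZ-\int|n|^2v\,DZ.
\]
The first term on the right equals $-\frac12\int(|n|^2+2\mu d)Z^2$. For the second,
\[
-\int|n|^2v\,DZ=\int\big\{|n|^2Z^2+\mu\bar n\,D(v^2)\big\}=\int\big\{|n|^2Z^2+\bar n^2v^2\big\}.
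\]
By \eqref{eq.d} the sum is $\int d^2\{\frac12(1-E)Z^2+\bar\eta^2v^2\}$. Taking twice the real part proves \eqref{id5}.
\end{proof}

\begin{proposition}\label{prop.sos}
For every smooth real tangent field $v$,
\begin{align}
G_0(v)&=\int\Big\{d^{-2}|\nb(d^2A)-2kv|^2+d^{-2}|\nb(d^2B)|^2+(d^2+k)|\Sigma|^2\Big\},\label{eq.G0}\\
G_1(v)&=\int d^2\Big\{|\Sigma|^2+|\Sigma-\eta v|^2+|\eta|^2|v|^2+5|v|^2\Big\}.\label{eq.G1}
\end{align}
\end{proposition}

\begin{proof}
Insert $\td A=A-2a$ and $\td B=B-2b$ in the definition of $G_0$ and apply \eqref{id5}. This gives
\begin{align*}
G_0(v)=\int d^2\Big\{&|\nb A|^2+|\nb B|^2+(3-5E)A^2+(3-E)B^2\\
&+2(a^2-b^2)+4(E-1)(Aa+Bb)+8Ea^2\Big\}.
\end{align*}
Since $d^2E=k$ is constant, the two cases of \eqref{id1} reduce this to
\begin{equation}\label{eq.G0b}
G_0(v)=\int d^2\Big\{|\nb A|^2+|\nb B|^2+(3-5E)A^2+(3-E)B^2+E(6a^2+2b^2)\Big\}.
\end{equation}
On the other hand, \eqref{eq.M} and $\dv(Ev)=-E(A+2a)$ give
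\begin{align*}
\int d^{-2}|\nb(d^2A)-2kv|^2&=\int d^2\Big\{|\nb A|^2+(2-6E)A^2-8EAa+4E^2|v|^2\Big\},\\
\int d^{-2}|\nb(d^2B)|^2&=\int d^2\Big\{|\nb B|^2+(2-2E)B^2\Big\},
\end{align*}
while \eqref{id2} and \eqref{id3} give
\[
\int(d^2+k)|\Sigma|^2=\int d^2\Big\{(1+E)(A^2+B^2)-4E^2|v|^2+8EAa+E(6a^2+2b^2)\Big\}.
\]
These three expressions add up to \eqref{eq.G0b}, which proves \eqref{eq.G0}.

The same substitution in $G_1$ gives
\[
G_1(v)=\int d^2\Big\{2(A^2+B^2)-4(Aa+Bb)+2(Bb-Aa)+4a^2+(3-2E)|v|^2\Big\}.
\]
Apply \eqref{id2}, \eqref{id1} and \eqref{id4} to the first, second and third terms. Since $a^2+b^2=|\eta|^2|v|^2$, we obtain
\[
G_1(v)=\int d^2\Big\{2|\Sigma|^2-2\re(\eta v\bar\Sigma)+2|\eta|^2|v|^2+5|v|^2\Big\},
\]
and this is \eqref{eq.G1}.
\end{proof}

\subsection{Nondegeneracy}

\begin{proof}[Proof of Theorem \ref{thrm.nondeg}]
Let $\Pi(v,w)$ denote the left side of \eqref{id4}. The right side of \eqref{eq.real} equals $2\si(\Pi(v'',v')-\Pi(v',v''))$. The symmetric term in \eqref{id4} cancels in this difference. The right side of \eqref{eq.real} is therefore at most
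\[
2|\si|\int d^2|\eta|\big(|v''||\Sigma_{v'}|+|v'||\Sigma_{v''}|\big)\le\sum_{w\in\{v',v''\}}\int d^2\big(|\Sigma_w|^2+\si^2|\eta|^2|w|^2\big).
\]
By Proposition \ref{prop.sos}, both of these terms also occur on the left side of \eqref{eq.real}. After cancelling them and dropping some nonnegative terms, we are left with
\[
\int d^{-2}|\nb(d^2A)-2kv|^2+5\si^2\int d^2|v|^2\le0.
\]
If $\si\ne0$, then $v=0$ and $f=A/(1+z)=0$, so $u=0$.

If $\si=0$, then $v=\nb\phi$ with $\phi=d^2A/(2k)$, and $f=A=-\Delta\phi=2E\phi$. By \eqref{eq.d}, the round metric multiplied by $E$ has curvature $E^{-1}(1+\dv\eta)=1$. It is thus isometric to the round metric, and the solutions of $-\Delta\phi=2E\phi$ form a space of dimension three. So the possible fields $u$ form a space of dimension at most three. The fields $\partial_{\mathbf b_j}U_{\mathbf b}$ belong to this space. They are linearly independent, because they solve the linearized equations in $\R^3$ with the forces $e_j\delta_0$.
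\end{proof}

\section{A resolvent argument}\label{sec.res}

We first invert the stationary linearized operator.

\begin{proposition}\label{prop.K0}
For every $c\in(1,\I]$, the operator $I+K_0$ is invertible on $L^3$.
\end{proposition}

\begin{proof}
We may assume that $c<\I$. The kernel $\kappa(x,y)$ of $K_0$ is homogeneous of degree $-3$ and satisfies $|\kappa(x,y)|\lesssim|x-y|^{-2}|y|^{-1}$. The substitution $\td v(\tau,\omega)=e^\tau v(e^\tau\omega)$ is an isometry of $L^3(\R^3)$ onto $L^3(\R;L^3(S^2))$. It turns $K_0$ into convolution in $\tau$ with the operators $\cK(\tau)$ on $L^3(S^2)$ whose kernels are $e^\tau\kappa(e^\tau\omega,\omega')$. For $\tau\neq0$ these kernels are continuous, so $\cK(\tau)$ is compact and depends continuously on $\tau$. Schur's test gives
\[
\|\cK(\tau)\|\lesssim e^\tau\int_{S^2}\frac{d\omega'}{|e^\tau\omega-\omega'|^2}=2\pi\log\coth\frac{|\tau|}2\in L^1(\R).
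\]
Hence $\widehat\cK(\si)=\int e^{-i\si\tau}\cK(\tau)\,d\tau$ is compact. By Theorem \ref{thrm.wiener} and the Fredholm alternative, it is enough to show that $I+\widehat\cK(\si)$ is injective for each $\si\in\R$.

Let $\psi$ lie in its kernel. Then $u=|x|^{-1+i\si}\psi(x/|x|)$ belongs to $L^{3,\I}$ and satisfies $u+K_0u=0$. Consequently
\begin{equation}\label{eq.whole}
-\Delta u+\nb\cdot(U^c\odot u)+\nb\pi=0,\qquad\nb\cdot u=0\qquad\text{in all of }\R^3.
\end{equation}
Here $\pi\in L^{3/2,\I}$ is a double Riesz transform of $U^c\odot u$, so it is homogeneous of degree $-2+i\si$. By interior regularity for the Stokes system, $(u,\pi)$ is smooth away from the origin. If $\si\ne0$, Theorem \ref{thrm.nondeg} gives $u=0$. If $\si=0$, it gives $u=\sum_j\alpha_j\partial_{\mathbf b_j}U_{\mathbf b}$, which solves the linearized equations with the force $\alpha\delta_0$. Comparing with \eqref{eq.whole}, we find $\alpha\cdot\varphi(0)=0$ for every divergence free test function $\varphi$. Thus $\alpha=0$.
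\end{proof}

\begin{lemma}\label{lem.fred}
For every $c\in(1,\I]$ and $\la\in\Lambda$, the operator $I+K_\la$ is Fredholm of index zero on $L^3$.
\end{lemma}

\begin{proof}
Let $\chi$ be the indicator function of the unit ball and $\chi'=1-\chi$. An integral operator with kernel in $L^3_xL^{3/2}_y$ is compact on $L^3$. This applies in particular to bounded kernels with bounded support. We use this fact three times.

First, $\chi K_0\chi'$ and $\chi'K_0\chi$ are compact. Indeed, restricting $\cK$ to $1/R<|\tau|<R$ changes them by $o(1)$ in norm as $R\to\I$. The restricted operators have bounded kernels with bounded support, since $\chi$ and $\chi'$ correspond to opposite half-lines in $\tau$.

Second, $K_\la\chi'$ is compact. Its kernel is bounded by $C|\Gamma_\la(x-y)||y|^{-1}\chi'(y)$, and $\Gamma_\la\in L^1$. Restricting the kernel to $|y|<R$ and $1/R<|x-y|<R$ therefore changes the operator by $o(1)$.

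Third, $(K_\la-K_0)\chi$ is compact, because by \eqref{eq.kernel} its kernel is bounded by $C(1+|x|)^{-2}|y|^{-1}\chi(y)$.

By the first fact and Proposition \ref{prop.K0}, the block diagonal operator $I+\chi K_0\chi+\chi'K_0\chi'$ is Fredholm. Hence so is $I+\chi K_0\chi$. By all three facts, $K_\la-\chi K_0\chi$ is compact, so $I+K_\la$ is Fredholm. Its index is constant for $1/c\in[0,1)$, and $K_\la=0$ when $c=\I$.
\end{proof}

We can now define the exceptional set:
\[
\cE=\{c\in(1,\I):\ I+K_1\text{ is not invertible on }L^3\}.
\]

\begin{proposition}\label{prop.res}
The set $\cE\cap[c_0,\I)$ is finite for every $c_0>1$. If $c\in\cE$, then $I+K_\la$ has a nontrivial kernel in $L^3$ for every $\la\in\Lambda$. If $c\in(1,\I]\setminus\cE$, then there are $2<m_0<3<m_1<4$ such that
\[
Q_\la=(I+K_\la)^{-1},\qquad\la\ne0,\quad|\arg\la|\le3\pi/4,
\]
exists on $L^{m_0}$ and on $L^{m_1}$, with bounds independent of $\la$. The two inverses agree on $L^{m_0}\cap L^{m_1}$.
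\end{proposition}

\begin{proof}
The values of $1/c$ in the unit disc for which $I+K_1$ is Fredholm form an open set. By Lemma \ref{lem.fred}, one of its components contains $[0,1)$. The operator is invertible at $1/c=0$. By Theorem \ref{thrm.fredholm}, it fails to be invertible at only finitely many points of $[0,1/c_0]$.

Now fix $c$ and consider the set of $\la\in\Lambda$ for which $I+K_\la$ is not invertible on $L^3$. By Theorem \ref{thrm.fredholm} this set is either discrete or all of $\Lambda$. By \eqref{eq.scaling} it is a union of rays. It is therefore empty if $c\notin\cE$ and equal to $\Lambda$ if $c\in\cE$. In the second case the kernels are nontrivial because the index is zero. In the first case, \eqref{eq.scaling} shows that the norms of $K_\la$ on $L^2$ and $L^4$, and of $Q_\la$ on $L^3$, depend only on $\arg\la$. By continuity they are bounded for $|\arg\la|\le3\pi/4$, and Theorem \ref{thrm.shn} applies.
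\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.rigid}]
By Proposition \ref{prop.K0}, Theorem \ref{thrm.shn} and \eqref{eq.interp}, the operator $I+K_0$ is invertible on $L^{3,\I}$. Let $u$ be as in the statement, with pressure $\pi$. Since $|u|\lesssim|x|^{-1}$, we have $|\nb u|+|\pi|\lesssim|x|^{-2}$ after adding a constant to $\pi$; see \cite{ST}. Integration by parts outside a small ball then shows that $u$ solves the stationary equations in $\R^3$ with a force $\mathbf b\delta_0$. Testing with fixed divergence free fields gives $|\mathbf b-\beta(c)e_3|\lesssim\e$. Hence $Y=\frac12(u+U_{\mathbf b})-U^c$ satisfies $\|Y\|_{3,\I}\lesssim\e$.

The forces cancel in the equation for $w=u-U_{\mathbf b}$. Since $w$ and its pressure decay at infinity, $w=-R_0((U^c+Y)\odot w)$, that is, $(I+K_0)w=-R_0(Y\odot w)$. By \eqref{eq.oneil} we get $\|w\|_{3,\I}\le C(c)\e\|w\|_{3,\I}$. So $w=0$ when $\e$ is small.
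\end{proof}

\section{A fixed point argument}\label{sec.fp}

In this section we fix $c\in(1,\I]\setminus\cE$ and take $m_0,m_1$ from Proposition \ref{prop.res}. Constants may depend on $c$.

\subsection{Linear estimates}
For $t>0$ let $\mathcal C_t$ be the boundary of $\{|\la|>1/t,\ |\arg\la|<3\pi/4\}$, oriented upward. Define
\[
T(t)=\frac1{2\pi i}\int_{\mathcal C_t}e^{\la t}Q_\la R_\la\,d\la,\qquad\cT F(t)=\int_0^tT(t-s)F(s)\,ds.
\]
The integrals are taken in $L^{m_0}$. Replacing $Q_\la$ by $I$ turns $\cT$ into $\cT_0$, so the next two lemmas also apply to $\cT_0$.

\begin{lemma}\label{lem.T}
Let $m_0<m<m_1$ and $m_0\le\ell\le m_1$. Then
\begin{equation}\label{eq.T}
\|T(t)F\|_{L^\ell}\lesssim t^{-1-\frac32(\frac1m-\frac1\ell)}\|F\|_{m_*,\I}.
\end{equation}
Moreover, $\int_0^\I e^{-\la t}T(t)\,dt=Q_\la R_\la$ for $\la>0$, as operators from $L^{m_*,\I}$ to $L^{m_0}$.
\end{lemma}

\begin{proof}
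Define $s\in(1,3/2)$ by $1/s=2/3+1/m_0-1/m$. By \eqref{eq.kernel} and scaling, $\|\Gamma_\la\|_{s,1}\lesssim|\la|^{1-3/(2s)}$ for $|\arg\la|\le3\pi/4$. Therefore
\[
\|Q_\la R_\la F\|_{L^{m_0}}\lesssim|\la|^{\frac32(\frac1m-\frac1{m_0})}\|F\|_{m_*,\I}.
\]
This gives \eqref{eq.T} for $\ell=m_0$. As the power of $|\la|$ is negative, it also gives the formula for the Laplace transform, by Fubini's theorem and Cauchy's formula.

Next, $\partial_\la R_\la=-(\la-\Delta)^{-1}R_\la$, and the same holds for $K_\la$. It follows that
\[
\partial_\la(Q_\la R_\la)=-Q_\la(\la-\Delta)^{-1}Q_\la R_\la.
\]
The resolvent $(\la-\Delta)^{-1}$ maps $L^{m_0}$ to $L^{m_1}$ with norm $O(|\la|^{-1+\frac32(1/m_0-1/m_1)})$. Hence
\[
\|\partial_\la(Q_\la R_\la)F\|_{L^{m_1}}\lesssim|\la|^{-1+\frac32(\frac1m-\frac1{m_1})}\|F\|_{m_*,\I}.
\]
One integration by parts in the definition of $T(t)$ now gives \eqref{eq.T} for $\ell=m_1$. The remaining cases follow from H\"older's inequality.
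\end{proof}

The first part of the next proof is the argument of Meyer \cite{Meyer}; see also Yamazaki \cite{Yam}.

\begin{lemma}\label{lem.meyer}
Let $m_0<m<m_1$ and $0\le\gamma\le3/4$. Then, with a constant independent of $\gamma$,
\begin{equation}\label{eq.meyer}
\sup_{t>0}t^\gamma\|\cT F(t)\|_{m,\I}\lesssim\sup_{t>0}t^\gamma\|F(t)\|_{m_*,\I}.
\end{equation}
If $F\in L^\I(0,\I;L^{m_*,\I})$, then also
\begin{equation}\label{eq.limsup}
\limsup_{t\to\I}\|\cT F(t)\|_{m,\I}\lesssim\limsup_{t\to\I}\|F(t)\|_{m_*,\I}.
\end{equation}
For such $F$, the function $\cT F$ belongs to $C([0,\I);L^{m_0})$, vanishes at $t=0$ and grows at most polynomially. If in addition $F$ is strongly continuous on $(0,\I)$, then $\cT F\in C((0,\I);L^{m,\I})$.
\end{lemma}

\begin{proof}
Suppose that $\|F(s)\|_{m_*,\I}\le1$ for $s<t$, and let $\tau>0$. Split $\cT F(t)=f_0+f_1$, where $f_0$ is the contribution of $t-s<\tau$. By \eqref{eq.T}, $\|f_j\|_{L^{m_j}}\lesssim\tau^{\frac32(1/m_j-1/m)}$ for $j=0,1$. Given $\alpha>0$, choose $\tau^{3/2}=\alpha^{-m}$. Chebyshev's inequality gives
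\[
|\{|\cT F(t)|>2\alpha\}|\lesssim\sum_{j=0,1}\alpha^{-m_j}\tau^{\frac32(1-m_j/m)}=2\alpha^{-m}.
\]
This proves \eqref{eq.meyer} for $\gamma=0$. For $\gamma>0$, apply this case to the part of $F$ with $s>t/2$. For $s<t/2$ use \eqref{eq.T} with $\ell=m$, noting that $\int_0^{t/2}(t-s)^{-1}s^{-\gamma}\,ds\lesssim t^{-\gamma}$.

Now let $F$ be bounded. By \eqref{eq.T} with $\ell=m$, the part of $F$ with $s<s_0$ contributes $O(s_0/t)$ to $\|\cT F(t)\|_{m,\I}$ when $t>2s_0$. Applying \eqref{eq.meyer} to the rest, with $s_0$ large, proves \eqref{eq.limsup}. The assertions in $L^{m_0}$ hold because, as a function with values in the operators from $L^{m_*,\I}$ to $L^{m_0}$, $T$ is continuous on $(0,\I)$ and bounded by a power of $t$ which is integrable at zero.

Finally, suppose that $F$ is continuous on $(0,\I)$, and cut it off continuously near $s=0$. The image of the truncated function is continuous by \eqref{eq.meyer}, since $\cT$ is causal and commutes with time translations. By the $O(s_0/t)$ bound, these images converge to $\cT F$ locally uniformly on $(0,\I)$.
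\end{proof}

\begin{lemma}\label{lem.equiv}
Let $F\in L^\I(0,\I;L^{3/2,\I})$ and $w\in L^\I(0,\I;L^{3,\I})$. Then $w=-\cT_0(U^c\odot w+F)$ if and only if $w=-\cT F$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.meyer}, either equation implies that $w\in C([0,\I);L^{m_0})$ with polynomial growth. For such $w$, each equation is equivalent to its Laplace transform at all $\la>0$. The transformed equations are $(I+K_\la)\widehat w=-R_\la\widehat F$ and $\widehat w=-Q_\la R_\la\widehat F$. These are equivalent because $I+K_\la$ is invertible on $L^{m_0}$.
\end{proof}

\subsection{Construction of the solution}
Fix exponents $m_0<m_-<3<m_+<m_1$ with $1/m_-+1/m_+=2/3$. Let $X_{m,\gamma}$ be the space with norm $\sup_{t>0}t^\gamma\|u(t)\|_{m,\I}$, and let $X=X_{3,0}$. By \eqref{eq.oneil} and Lemma \ref{lem.meyer}, there is $C_0$ such that
\begin{equation}\label{eq.bilinear}
\|\cT(Y\odot w)\|_{X_{m,\gamma}}\le C_0\|Y\|_X\|w\|_{X_{m,\gamma}},\qquad m\in\{m_-,3,m_+\},\quad0\le\gamma\le\tfrac34,
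\end{equation}
and such that, for $w\in X$,
\begin{equation}\label{eq.bilimsup}
\limsup_{t\to\I}\|\cT(Y\odot w)(t)\|_{3,\I}\le C_0\|Y\|_X\limsup_{t\to\I}\|w(t)\|_{3,\I}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thrm.well}]
The assertion about $\cE$ is in Proposition \ref{prop.res}. Put $V=U-U^c$, modified on a null set of times so that $\|V\|_X\le\e$. Define
\[
Su_0=e^{t\Delta}u_0-\cT(U^c\odot e^{t\Delta}u_0).
\]
By \eqref{eq.bilinear}, $S$ is bounded from $L^{m,\I}$ to $X_{m,0}$ for $m\in\{m_-,3,m_+\}$. Apply Lemma \ref{lem.equiv} to $w=u-e^{t\Delta}u_0$. It shows that $u\in X$ is a mild solution if and only if
\begin{equation}\label{eq.fp}
u=Su_0-\cT\big((V+\tfrac12u)\odot u\big).
\end{equation}
Let $\e'=1/(8C_0)$, and choose $\e\le\e'$ so small that $\|u_0\|_{3,\I}\le\e$ implies $\|Su_0\|_X\le\e'/2$. By \eqref{eq.bilinear}, the right side of \eqref{eq.fp} maps the closed ball of radius $\e'$ in $X$ to itself, with Lipschitz constant at most $1/4$. This proves existence and uniqueness.

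To pass to $L^{3,q}$, we freeze $Y=V+\frac12u$, which satisfies $C_0\|Y\|_X\le1/4$. Consider the linear operator
\begin{equation}\label{eq.Phi}
\Phi=\sum_{j\ge0}\big(-\cT(Y\odot\,\cdot\,)\big)^jS,
\end{equation}
acting on fields which need not be divergence free. By \eqref{eq.fp}, $u=\Phi u_0$. By \eqref{eq.bilinear}, $\Phi$ is bounded from $L^{m_\pm,\I}$ to $X_{m_\pm,0}$. Interpolating at each fixed time with \eqref{eq.interp} gives
\begin{equation}\label{eq.Phiq}
\sup_{t>0}\|\Phi\varphi(t)\|_{3,q}\le C(c,q)\|\varphi\|_{3,q},\qquad1\le q\le\I.
\end{equation}

It remains to prove continuity. If $\varphi\in C_c^\I$, then $\Phi\varphi-e^{t\Delta}\varphi=-\cT(U^c\odot e^{t\Delta}\varphi+Y\odot\Phi\varphi)$. By Lemma \ref{lem.meyer}, this is bounded in $L^{m_+,\I}$, continuous in $L^{m_0}$ and zero at $t=0$. By \eqref{eq.interp} it is continuous in $L^{3,1}$. When $q<\I$, density and \eqref{eq.Phiq} then give $u\in C([0,\I);L^{3,q})$.

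When $q=\I$, the field $u-e^{t\Delta}u_0$ is bounded in $L^{3,\I}$ and continuous in $L^{m_0}$, so $u$ is weak-$*$ continuous. If $V$ is strongly continuous on $(0,\I)$, then by Lemma \ref{lem.meyer} so are the Picard iterates for \eqref{eq.fp}. They converge to $u$ in $X$.
\end{proof}

\section{Decay, and when it fails}\label{sec.decay}

\begin{proof}[Proof of Theorem \ref{thrm.stab}]
We keep the notation of Section \ref{sec.fp}. Let $\gamma_\pm=1-3/(2m_\pm)$. These numbers lie in $[0,3/4]$ and have mean $1/2$. The heat flow maps $L^{3/2}$ boundedly into $X_{m_\pm,\gamma_\pm}$. By \eqref{eq.bilinear} and \eqref{eq.Phi}, so do $S$ and $\Phi$. The inequality in \eqref{eq.interp} now gives
\begin{equation}\label{eq.rate}
\|\Phi\varphi(t)\|_{3,1}\lesssim t^{-1/2}\|\varphi\|_{L^{3/2}}.
\end{equation}
Part (iii) follows by Riesz-Thorin interpolation between \eqref{eq.rate} and the case $q=3$ of \eqref{eq.Phiq}.

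For (i), let $\varphi\in C_c^\I$. By \eqref{eq.Phiq} and \eqref{eq.rate},
\[
\limsup_{t\to\I}\|u(t)\|_{3,q}\le C(c,q)\|u_0-\varphi\|_{3,q}.
\]
The right side can be made arbitrarily small when $q<\I$.

For (ii), write $[w]=\limsup_{t\to\I}\|w(t)\|_{3,\I}$. By \eqref{eq.fp} and \eqref{eq.bilimsup},
\[
[u]\le\big(1+C_0\|U^c\|_{3,\I}\big)[e^{t\Delta}u_0]+\tfrac14[u].
\]
Since $[u]$ is finite, this is the upper bound. For the lower bound, Definition \ref{def.mild} gives $e^{t\Delta}u_0=u+\cT_0((U+\frac12u)\odot u)$, and we apply \eqref{eq.limsup} to $\cT_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm.exc}]
Let $c\in\cE$ and $\la\in\Lambda$. By Proposition \ref{prop.res} there is a nonzero $\phi\in L^3$ with $\phi=-K_\la\phi$. This field is divergence free, and applying $\la-\Delta$ gives the stated equation.

Now take $\la=i$. Integrating the derivative of $s\mapsto e^{(t-s)\Delta}e^{is}\phi$ over $(0,t)$ gives
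\[
e^{it}\phi=e^{t\Delta}\phi-\cT_0(U^c\odot e^{is}\phi)(t).
\]
For $\delta>0$ put $u=\delta\re(e^{it}\phi)$ and $U=U^c-\frac12u$. Then $u\otimes u+U\odot u=U^c\odot u$, so $u$ is a mild solution of \eqref{eq.PNS} with data $\delta\re\phi$. It is periodic and not identically zero. Both $u$ and $U-U^c$ have norm at most $\delta\|\phi\|_{L^3}$ in $L^\I(0,\I;L^3)$.
\end{proof}

\end{document}
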